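\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Hel}{\operatorname{Hel}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Bin}{\operatorname{Bin}}
\newcommand{\E}{\mathbb E}
\newcommand{\Pbb}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cc}{\mathsf c}
\newcommand{\tO}{\widetilde O}

\title{Cutoff for position-dependent shelf and riffle shuffles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A deck of $n$ cards is dealt into $a$ piles, the card in position $i$ going to pile $j$ with probability $p_j(i/n)$. A prescribed set of piles is reversed, and the piles are stacked. Constant $p_j$ give the asymmetric shelf shuffles and the inverses of the biased riffle shuffles. Nonconstant $p_j$ give shuffles whose interleaving is not uniform. We prove that the repeated shuffle has cutoff in total variation for every choice of smooth positive $p_j$ and of reversed piles. The window is $O(\log\log n)$ when the $p_j$ are analytic. The same holds for the shuffles that Lalley attached to Lebesgue-preserving expanding maps with smooth full branches. Near the symmetric riffle shuffle and near the symmetric shelf shuffle, we compute the cutoff time from the pressure function of the map. We also show that no shuffle in this family beats the constant in $\frac54\log_a n$, and that no riffle shuffle in it beats the constant in $\frac32\log_a n$.
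\end{abstract}

\maketitle

\section{Introduction}

How many times must a shuffle be repeated before the deck is close to uniform? For the Gilbert--Shannon--Reeds riffle shuffle, Bayer and Diaconis~\cite{BD} showed that the total variation distance falls abruptly from $1$ to $0$ after $\frac32\log_2 n$ shuffles. Such a transition is called a cutoff. For riffle shuffles with a biased cut, Lalley~\cite{L00} proved lower bounds and conjectured the mixing time, and Sellke~\cite{Sel} proved cutoff at that time. Sellke, Shi, and Wang~\cite{SSW} extended this to general laws for the pile sizes.

Shelf shufflers, which reverse some of their piles, were first analyzed by Diaconis, Fulman, and Holmes~\cite{DFH}. Chen and Ottolini~\cite{CO} proved that the symmetric machine with $m$ shelves has cutoff after $\frac54\log_{2m}n$ passes. Tripathi~\cite{Tri} found how many shelves a single pass of the asymmetric machine needs. He also showed that asymmetric shelf shuffles are not closed under composition, and asked for the mixing time under repetition.

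In all these works the interleaving is uniform: given the pile sizes, all assignments of cards to piles are equally likely. The authors of~\cite{SSW} single out the removal of this assumption as the main remaining challenge. The assumption fails for a dealer whose left hand releases faster at the start of the riffle than at the end. It also fails for a machine whose bias drifts as the input stack shrinks. We study the following model of such shuffles.

\begin{definition}[Position-dependent shuffle]\label{def:model}
Fix $a\ge2$, signs $s_1,\dots,s_a\in\{\pm1\}$, and $C^\infty$ functions $p_1,\dots,p_a:[0,1]\to(0,1)$ with $\sum_jp_j=1$, called profiles. In one pass, the card in position $i$ joins pile $j$ with probability $p_j(i/n)$, independently of the other cards. Pile $j$ keeps the relative order of its cards if $s_j=1$ and reverses it if $s_j=-1$. The piles are then stacked in the order $1,\dots,a$.
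\end{definition}

If all signs are $+1$, the inverse of a pass is a riffle shuffle in which position $i$ of the new deck is filled from packet $j$ with probability $p_j(i/n)$. A shuffle and its inverse mix at the same rate.

We prove cutoff for every shuffle of this kind. With constant profiles, the cards receive independent sequences of pile labels, and the deck is exactly uniform when these sequences are distinct. This is the starting point of~\cite{L00,Sel}. Both facts fail here, since the label of a card depends on its position, which depends on the past of all the cards. Our proof instead studies entropy as a function of the \emph{size of the deck}, and it does not require knowing the mixing time.

\subsection{Setup and main results}

Let $\nu_n$ be the uniform measure on $S_n$. Let $d_n(K)$ be the total variation distance between $\nu_n$ and the law of the deck after $K$ independent passes.

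\begin{theorem}\label{thm:cutoff}
Every position-dependent shuffle has cutoff. More precisely, there are integers $t_n\asymp\log n$ and $w_n=o(\log n)$ such that
\[
d_n(t_n-1)\to1,\qquad d_n(t_n+w_n)\to0 .
\]
If the profiles are real analytic on $[0,1]$, one can take $w_n=O(\log\log n)$.
\end{theorem}

To locate $t_n$, we attach an interval map to the shuffle. Divide $[0,1]$ into consecutive intervals $I_1,\dots,I_a$ with $|I_j|=\int_0^1p_j$. Let $\psi_j:[0,1]\to I_j$ be the bijection with $\psi_j'=s_jp_j$, and put $T=\psi_j^{-1}$ on $I_j$. The map $T$ is expanding and preserves Lebesgue measure. For a word $w=w_1\cdots w_k$ of length $|w|=k$, write
\[
\psi_w=\psi_{w_1}\circ\dots\circ\psi_{w_k},\qquad p_w=|\psi_w'|,\qquad I_w=\psi_w([0,1]).
\]
We call $I_w$ a \emph{cylinder} of depth $k$. The negative of the pressure of $-\beta\log|T'|$ is
\[
\tau(\beta)=-\lim_{k\to\infty}\frac1k\log\sum_{|w|=k}|I_w|^\beta .
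\]
This function is concave, strictly increasing, and unbounded, with $\tau(1)=0$. For $r\in\{2,3\}$, define $\beta_r$ and $\cc_r$ by
\[
\tau(\beta_r)=2\tau(r),\qquad \cc_r=\frac{2r-1+\beta_r}{4\tau(r)} .
\]
For constant profiles, $\cc_2$ is the ``cold spot'' constant of~\cite{L00,Sel}.

\begin{theorem}\label{thm:location}
For each $a$ there is $\varepsilon>0$ with the following property. Suppose that $\|p_j-1/a\|_{C^2}\le\varepsilon$ for all $j$.
\begin{enumerate}
\item If all signs are equal, then $t_n\sim\cc_2\log n$.
\item If $\sum_js_j=0$, then $t_n\sim\cc_3\log n$.
\end{enumerate}
\end{theorem}

The lower bounds hold without any smallness assumption.

\begin{theorem}\label{thm:lower}
Every position-dependent shuffle satisfies $t_n\ge(\cc_3-o(1))\log n$. If all signs are equal, then also $t_n\ge(\cc_2-o(1))\log n$. Moreover,
\[
\cc_3\ge\frac5{4\log a},\qquad \cc_2\ge\frac3{2\log a},
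\]
and both inequalities are strict unless $p_j\equiv1/a$ for all $j$.
\end{theorem}

Thus any fixed bias or drift makes a riffle shuffle or a shelf shuffle slower to leading order.

We do not have a formula for $t_n$ far from the symmetric profiles, and we do not prove that $t_n/\log n$ always converges. Already for constant profiles, a second obstruction takes over at large bias~\cite{Sel}. Our method also does not cover shuffles in which neighbouring cards have correlated labels, such as the clumpy shuffles of~\cite{JM}.

\subsection{Shelf shuffles under repetition}

The $(m,p)$-shelf shuffle of~\cite{Tri} is the case $a=2m$ with signs $+,-,+,-,\dots$ and profiles $p/m,(1-p)/m,p/m,\dots$. Theorem~\ref{thm:cutoff} gives cutoff under repetition, even when $p$ and the shelf probabilities vary along the deck. Theorem~\ref{thm:location}(2) gives the number of passes when the machine is close to symmetric. For constant $p$, the formula uses $\tau(\beta)=(\beta-1)\log m-\log(p^\beta+(1-p)^\beta)$.

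In particular, the leading constant is continuous at the symmetric machine. A single pass behaves differently: there any fixed bias raises the required number of shelves from $n^{5/4}$ to $n^{3/2}$~\cite{Tri}.

\subsection{Shuffles generated by expanding maps}

Following Lalley~\cite{L96}, drop $n$ independent uniform points in $[0,1]$ and record how $T$ reorders them. We call the resulting permutation a \emph{$T$-shuffle}. The doubling map gives the Gilbert--Shannon--Reeds shuffle. Every Lebesgue-preserving map with $a$ branches, each a $C^\infty$ diffeomorphism onto $[0,1]$, comes from Definition~\ref{def:model}. Lalley~\cite{L99} proved entropy lower bounds on the mixing times of riffle shuffles with an associated dynamical system.

\begin{corollary}\label{cor:lalley}
The random walk on $S_n$ driven by independent $T$-shuffles satisfies Theorem~\ref{thm:cutoff}, with the same $t_n$ and $w_n$.
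\end{corollary}

\section{Proofs}

We first deduce Theorem~\ref{thm:cutoff} from Propositions~\ref{prop:before} and~\ref{prop:after}. These are proved after some preliminaries. The last two subsections prove Theorems~\ref{thm:lower} and~\ref{thm:location}.

Throughout, $n$ is large, and $C,c>0$ denote constants independent of $n$. We write $X\lesssim Y$ or $X=\tO(Y)$ if $|X|\le Y\log^Cn$. The symbol $\asymp$ means equality up to constant factors. We ignore endpoints of cylinders.

\subsection{Proof of Theorem~\ref{thm:cutoff}}

Let $x_{(1)}<\dots<x_{(k)}$ be an ordered sample of $k$ independent points with density $\rho$ on $[0,1]$. Its \emph{sequence at depth $K$} is
\[
U=(U_1,\dots,U_k),\qquad U_i=T^Kx_{(i)} .
\]
Its \emph{pattern} is the permutation in $S_k$ giving the relative order of the $U_i$. Let $D_K(\rho,k)$ be the relative entropy of $U$ with respect to Lebesgue measure on $[0,1]^k$, and write $D_K(k)$ when $\rho=1$. For a large constant $B$, put
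\[
N=\lfloor n/\log^Bn\rfloor,\qquad t_n=\min\{K:D_K(N)\le\log^2n\}.
\]

We allow a little freedom in the profiles. A sequence of passes is \emph{admissible} if pass $l$ uses profiles $q_{l,j}$ with
\[
\|q_{l,j}-p_j\|_{C^2}\le1,\qquad \|q_{l,j}-p_j\|_{C^{1/2}}\le n^{-1/2}\log^3n .
\]
Here the H\"older norm includes the supremum norm.

\begin{proposition}\label{prop:before}
We have $t_n=O(\log n)$. If $B$ is large enough, then for each $K<t_n$ there is a set $E\subseteq S_n$ with $\nu_n(E)\le1/n$ such that, after any $K$ admissible passes, the deck lies in $E$ with probability at least $1-1/n$.
\end{proposition}

\begin{proposition}\label{prop:after}
There is $w_n=o(\log n)$, with $w_n=O(\log\log n)$ for analytic profiles, such that the distance to $\nu_n$ after $t_n+w_n$ admissible passes tends to zero, uniformly in the passes.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:cutoff}]
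Apply the two propositions with $q_{l,j}=p_j$. Since $K$ passes produce at most $a^{nK}$ permutations, Proposition~\ref{prop:after} also forces $t_n\ge c\log n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lalley}]
Given $Tx=v$, a uniform point $x$ lies in $I_j$ with probability $p_j(v)$. So the inverse of a $T$-shuffle is a pass in which card $i$ uses the probabilities $p_j(V_i)$, where $V_1<\dots<V_n$ are fresh uniform order statistics.

Let $e$ be the piecewise linear function with $e(0)=0$ and $e(i/n)=V_i-i/n$, extended by constants. By Bernstein's inequality, $\|e\|_{C^{1/2}}\le n^{-1/2}\log^2n$ with probability $1-O(1/n)$. On this event, mollify $e$ at scale $n^{-1/4}$. The result $\tilde e$ obeys the same H\"older bound, and $\|\tilde e\|_{C^2}\lesssim n^{-1/8}$, $\|\tilde e-e\|_\infty\lesssim n^{-5/8}$.

Extend the $p_j$ smoothly, keeping their sum equal to $1$. The profiles $q_j(u)=p_j(u+\tilde e(u))$ are admissible. Using them in place of $p_j(V_i)$ changes the law of a pass by $\tO(n^{-1/4})$ in relative entropy. Hence $O(\log n)$ inverse $T$-shuffles are within $o(1)$ in total variation of a mixture of admissible sequences. Both propositions pass to mixtures.
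\end{proof}

\subsection{Preliminaries}

\subsubsection{The map $T$}

Put $\kappa=\max_j\|p_j\|_\infty<1$. The transfer operator $\cL$ is given by $\cL^kg=\sum_{|w|=k}p_w\cdot g\circ\psi_w$. If $x$ has density $g$, then $Tx$ has density $\cL g$. Also $\cL1=1$, so $\cL$ does not increase the supremum norm. Parts (a) and (b) below are classical.

\begin{lemma}\label{lem:map}
\begin{enumerate}
\item[(a)] For each $q$ we have $|p_w^{(q)}|\le C_qp_w$, uniformly in $w$. In particular $p_w\asymp|I_w|$ and $|I_{vw}|\asymp|I_v||I_w|$.
\item[(b)] There is $\theta\in(\kappa,1)$ with $\|\cL^kg-\int g\|_\infty\le C\theta^k\operatorname{Lip}(g)$. If instead $|g(u)-g(u')|\le(|u-u'|+1/n)^{1/2}$, then $\|\cL^kg-\int g\|_\infty\le C(\theta^k+1/n)^{1/2}$.
\item[(c)] There is $M_0=n^{o(1)}$, with $M_0\lesssim1$ for analytic profiles, such that every finite sum $s=\sum c_wp_w$ with $c_w\ge0$ and $\int s\le2$ satisfies
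\[
\|s'\|_\infty\le M_0\bigl(\|s-1\|_1+1/n\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $\log p_w=\sum_l\log p_{w_l}\circ\psi_{w_{l+1}\cdots w_k}$. If the claim holds below order $q$, the derivatives of $\psi_v$ of orders $1,\dots,q$ are $O(\kappa^{|v|})$. So those of $\log p_w$ are bounded, which gives the claim at order $q$. For analytic profiles, each $\psi_j$ contracts a small complex neighbourhood of $[0,1]$ into itself. The same sum gives $|p_w|\le C|I_w|$ there, so $C_q\le C^{q+1}q!$.

(b) By (a), the probability vectors $(p_w(u))_{|w|=k}$ and $(p_w(u'))_{|w|=k}$ are within $\min(1-c,C|u-u'|)$ in total variation. Hence
\[
|\cL^kg(u)-\cL^kg(u')|\le\min(1-c,C|u-u'|)\operatorname{osc}(g)+\kappa^k|u-u'|\operatorname{Lip}(g).
\]
For a large fixed $k$, the operator $\cL^k$ therefore strictly contracts the seminorm $\operatorname{osc}+\frac c{2C}\operatorname{Lip}$. This proves the first bound. By duality, $\sum_{|w|=k}p_w(u)\delta_{\psi_wu}$ can be coupled with Lebesgue measure at mean distance $C\theta^k$. Jensen's inequality gives the second bound.

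(c) On an interval of length $\delta$, Markov's inequality for polynomials of degree $q$ gives $\|P'\|_\infty\le2q^2\delta^{-1}\|P\|_\infty$, and hence $\|P\|_\infty\le8q^2\delta^{-1}\|P\|_1$. Applying this to the Taylor polynomials of $s-1$ gives
\[
\|s'\|_\infty\le16q^4\delta^{-2}\Bigl(\|s-1\|_1+\frac{C\,C_{q+1}\,\delta^{q+2}}{(q+1)!}\Bigr).
\]
In general, take $\delta=n^{-1/q}$ and let $q\to\infty$ slowly. For analytic profiles, take $\delta$ a small constant and $q=\lceil\log n\rceil$.
\end{proof}

For $0<\delta\le1$, let $\mathcal V_\delta$ index the maximal cylinders of length at most $\delta$. They partition $[0,1]$, and their lengths are $\asymp\delta$. By (a) and Fekete's lemma,
\begin{equation}\label{eq:pressure}
\sum_{|w|=k,\ I_w\subseteq I_v}|I_w|^\beta\asymp|I_v|^\beta e^{-(k-|v|)\tau(\beta)}\qquad(k\ge|v|).
\end{equation}
Take $\beta=\beta_r$ and $k$ large, and sum over $v$. This gives, for $|I_{v'}|\ge\delta$,
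\begin{equation}\label{eq:stopping}
\sum_{v\in\mathcal V_\delta,\ I_v\subseteq I_{v'}}e^{2\tau(r)(|v|-|v'|)}\asymp(|I_{v'}|/\delta)^{\beta_r}.
\end{equation}

\subsubsection{Entropy and the size of the sample}

For a random vector $X$, let $\Ent(X)$ be the relative entropy of its law with respect to a product measure $\mu^{\otimes k}$. Unless stated otherwise, $\mu$ is Lebesgue measure. Let $\Ent(X\mid Z)$ be the mean relative entropy of the conditional law. Then $\Ent(X\mid Z)=\Ent(X)+I(X;Z)$, and the mutual information $I(X;Z)$ lies between $0$ and the Shannon entropy of $Z$.

We use the following standard facts, along with the Efron--Stein and Pinsker inequalities; see~\cite{BLM}. The relative entropies of disjoint groups of coordinates sum to at most $\Ent(X)$. If $A$ is an independent uniform $j$-subset of the $k$ coordinates, Han's inequality states that $\Ent(X_A\mid A)\le\frac jk\Ent(X)$. Consequently $D_K(\rho,k)/k$ is nondecreasing in $k$. Since $T$ preserves Lebesgue measure, $D_K(\rho,k)$ is nonincreasing in $K$.

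Write $\Hel(P,Q)=\int(\sqrt{dP}-\sqrt{dQ})^2$. This is at least $\TV(P,Q)^2$ and at most the relative entropy. If $f=dP/dQ$, then $\Hel(P,Q)\le2\Var_Q(\sqrt f)$. By Cauchy--Schwarz,
\begin{equation}\label{eq:hel}
(\E_Pg-\E_Qg)^2\le2\Hel(P,Q)\,(\E_Pg^2+\E_Qg^2).
\end{equation}

The next lemma adapts the varentropy and information-differential method of Salez and Pedrotti--Salez~\cite{Sal,PS}. Here the sample size plays the role of time.

\begin{lemma}\label{lem:varentropy}
If the pattern of $2N$ uniform points at depth $K$ is within $1/2$ of $\nu_{2N}$ in total variation, then $D_K(N)\le C\log N$.
\end{lemma}

\begin{proof}
Let $\sigma_k$ be the pattern of the first $k$ points of an i.i.d.\ sequence. Let $f_k$ be its density with respect to $\nu_k$, and put $h_k=\E\log f_k(\sigma_k)$.

The points and their images define two linear orders on $\{1,\dots,k\}$. Given these orders on $\{1,\dots,k-1\}$, there are $k^2$ ways to insert $k$. The ratio $G=f_k(\sigma_k)/f_{k-1}(\sigma_{k-1})$ is $k^2$ times the conditional probability of the way that occurs. On $[0,k^2]$ we have $y\log^2y\le C(\log k)(y\log y-y+1)$. So the Efron--Stein inequality gives
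\[
\Var(\log f_k(\sigma_k))\le k\,\E\log^2G\le Ck(\log k)(h_k-h_{k-1}).
\]
For $k\le2N$, the law of $\sigma_k$ is within $1/2$ of $\nu_k$, so $f_k(\sigma_k)\le4$ with probability at least $1/3$. If $h_N\ge3$, Chebyshev's inequality then gives $h_k^2\le CN(\log N)(h_k-h_{k-1})$ for $N<k\le2N$. Thus $1/h_{k-1}-1/h_k\ge c/(N\log N)$. Summing over $k$ yields $h_N\le C\log N$.

Finally, $D_K(N)=h_N+I(\sigma_N;V)$, where $V_1<\dots<V_N$ are the sorted values of the $U_i$. Given $V$, the point with image $V_i$ lies in $I_w$, $|w|=K$, with probability $p_w(V_i)$, independently over $i$. These words determine $\sigma_N$. Comparing with the laws $(p_w(i/N))_w$ and using Lemma~\ref{lem:map}(a), we get $I(\sigma_N;V)\le C\sum_i\E(V_i-i/N)^2\le C$.
\end{proof}

Han's inequality shows that passing from $N_1$ points to $k$ points gains a factor $k/N_1$. The next lemma gains the square of this factor, provided that single coordinates are well mixed. It is the main step in the proof of cutoff.

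\begin{lemma}\label{lem:square}
Fix $\rho$, $K$, and the reference measure $\mu$. Let $D(j)$ be the relative entropy of the sequence of $j$ points. Let $2\le k\le N_1/2$, and let $U$ be the sequence of $k$ points. Suppose that the $\mu$-densities $f_i$ of the $U_i$ satisfy $W:=\sum_i\|f_i-1\|_\infty^2\le1$. Then
\[
\Hel(\operatorname{Law}(U),\mu^{\otimes k})\le8W+Ch^2,\qquad h:=\frac k{N_1}\bigl(D(N_1)+\log(N_1+1)\bigr).
\]
\end{lemma}

\begin{proof}
Take a point $x_0$ with image $U_0=T^Kx_0$, and $k-1$ further points. Put $Y=(i,V)$, where $i$ is the rank of $x_0$ and $V$ is the sequence of the other points. The rank $i$ is uniform and independent of the full sequence $U$. Let $G(u,Y)$ be the $\mu$-density of $U_0$ given $Y$, and put
\[
g=\frac{G-1}{G+1},\qquad b=\E\int g\,(G-1)\,d\mu=\E\int g^2(G+1)\,d\mu .
\]
Apply the Efron--Stein inequality to the square root of the density of $U$. This gives
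\[
\Hel(\operatorname{Law}(U),\mu^{\otimes k})\le2k\,\E\int(\sqrt G-1)^2d\mu\le2kb .
\]
We may therefore assume $kb>4W$, and we must show $kb\le Ch^2$.

\emph{A centred test function.} Put $g_1=g-\int g\,d\mu$, $g_2(u,i)=\E[g_1(u,Y)\mid i]$, and $\varphi=g_1-g_2$. Then $\int\varphi\,d\mu=0$, and $\E[\varphi(u,Y)\mid i]=0$ for each $u$. Both $\E\int\varphi^2d\mu$ and $\E\int g_2^2\,d\mu$ are at most $b$. Since $f_i\le2$,
\[
\E\varphi(U_0,Y)=b-\E\int g_2(f_i-1)\,d\mu\ge b-\sqrt{bW/k}\ge\frac b2,\qquad \E\varphi(U_0,Y)^2\le9b .
\]

\emph{Its mean given $x_0$.} Let $P_x$ be the law of $Y$ given $x_0=x$. Let $Q_x$ be obtained by drawing $i$ from $P_x$ and then drawing $V$ from its law given $i$ alone. We claim that $\Ent(V\mid i)\le h$ under both laws.

Under $Q_x$, the vector $V$ given $i$ is a marginal of $U$, and $D(k)\le h$. Under $P_x$, realize the $k-1$ points as a uniform subset $A$ of the ranks in a sample of $N_1$ points. Let $Z$ count the points of that sample to the left of $x$. Then $i$ is a function of $(A,Z)$, and Han's inequality gives $\Ent(V\mid A,Z)\le h$. This proves the claim, and so $\Hel(P_x,Q_x)\le4h$.

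The function $\varphi(u,\cdot)$ has mean zero under $Q_x$. By~\eqref{eq:hel}, its mean $\bar\varphi(x,u)$ under $P_x$ satisfies
\[
\bar\varphi(x,u)^2\le8h\bigl(\E_{P_x}\varphi(u,Y)^2+\E_{Q_x}\varphi(u,Y)^2\bigr).
\]
Let $U'\sim\mu$ be independent of everything. At $(x,u)=(x_0,U_0)$, the two terms in brackets have means at most $9b$ and $\E\int\varphi^2f_i\,d\mu\le2b$. At $(x,u)=(x_0,U')$, both have means at most $b$. In either case $\E\bar\varphi^2\le Chb$.

\emph{Averaging.} Keep $x_0$, and take $R=\lfloor N_1/2k\rfloor$ independent samples of $k-1$ points. They give $Y_1,\dots,Y_R$, which are i.i.d.\ given $x_0$. Put $S(u)=R^{-1}\sum_l\varphi(u,Y_l)$. Then
\[
\E S(U_0)\ge b/2,\qquad \E S(U')=0,\qquad \E S(U_0)^2+\E S(U')^2\le Cb(R^{-1}+h)\le Cbh .
\]
For $\lfloor N_1/2\rfloor\le j<N_1$, let $(i^*,V^*)$ be defined like $Y$, but with $j$ further points. The variables $Y_1,\dots,Y_R$ can be generated from $(i^*,V^*)$ by independent subsampling. By the chain rule,
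\[
\Ent(U_0\mid Y_1,\dots,Y_R)\le\Ent(U_0\mid i^*,V^*)=D(j+1)-\Ent(V^*\mid i^*)\le D(j+1)-D(j).
\]
For some $j$ the right side is at most $2D(N_1)/N_1\le2h/k$. Now apply~\eqref{eq:hel} to the laws of $(U_0,Y_1,\dots,Y_R)$ and $(U',Y_1,\dots,Y_R)$. We get $b^2\le C(h/k)\,bh$, as required.
\end{proof}

\subsubsection{The shuffle as a change of measure}

Consider $K$ admissible passes. Give the cards independent uniform coordinates $u_0$, and let the initial deck be ordered by these coordinates. When a card joins pile $\xi_l$ in pass $l$, set $u_l=\psi_{\xi_l}(u_{l-1})$. After $l$ passes the deck is ordered by the coordinates $u_l$. Let $y_l$ be the position of the card at that time, divided by $n$.

The final coordinate $x=u_K$ determines the whole history, through $u_l=T^{K-l}x$. The shuffled deck is the pattern at depth $K$ of the $n$ final coordinates. Let $\Pbb$ be their law. If each card chose its pile with probabilities $p_j(u_{l-1})$, their law would be Lebesgue measure $\Q$ on $[0,1]^n$. Therefore
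\[
\frac{d\Pbb}{d\Q}=e^\Lambda,\qquad \Lambda=\sum_{l=1}^K\Lambda_l,\qquad
\Lambda_l=\sum_{\text{cards}}\log\frac{q_{l,\xi_l}(y_{l-1})}{p_{\xi_l}(u_{l-1})}.
\]
Each $\Lambda_l$ is a symmetric function of the $n$ coordinates $u_l$. Call a function $\phi$ on $[0,1]$ \emph{regular} if $|\phi|\lesssim n^{-1/2}$ and
\[
|\phi(u)-\phi(u')|\lesssim n^{-1/2}(|u-u'|+1/n)^{1/2}\quad\text{whenever $u,u'$ lie in the same $I_j$}.
\]

\begin{lemma}\label{lem:change}
Let $K=O(\log n)$.
\begin{enumerate}
\item[(a)] There is a constant $B_0$ such that $\Pbb(E)\le n^{-9}+\exp(\log^{B_0}n)\,\Q(E)$ for every event $E$.
\item[(b)] We have $|\Lambda_l|\le Cn$. Every mixed second difference of $\Lambda_l$ in two distinct cards is at most $C/n$ in absolute value.
\item[(c)] Fix $B_1$. Outside an event of $\Q$-probability $\exp(-\log^{B_1}n)$, the following holds for every $l$ and every card. As a function of the coordinate $u_l$ of that card, $\Lambda_l$ is a constant plus a regular function.
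\end{enumerate}
\end{lemma}

\begin{proof}
(a) Work under $\Pbb$. By Hoeffding's inequality, with probability $1-n^{-11}$ all cards satisfy $y_0=u_0+\tO(n^{-1/2})$ and $y_l=\psi_{\xi_l}(y_{l-1})+\tO(n^{-1/2})$ for all $l$. Since the $\psi_j$ are contractions, this gives $|y_l-u_l|\lesssim n^{-1/2}$.

Condition on a past in which this bound holds at time $l-1$. The $n$ terms of $\Lambda_l$ are then independent and $\tO(n^{-1/2})$. Their means are relative entropies, of size $\tO(1/n)$. Another application of Hoeffding's inequality gives $\Pbb(\Lambda>\log^{B_0}n)\le n^{-9}$, which implies (a).

(b) Moving one card changes every other rank by at most one. So the terms of the two cards contribute $O(1/n)$ to the mixed difference, and each other term contributes $O(1/n^2)$.

(c) Let $v_1<\dots<v_{n-1}$ be the coordinates $u_{l-1}$ of the other cards, and let $j_i$ be their piles. Put $y(v)=(1+\#\{i:v_i<v\})/n$. If the chosen card has $u_l=\psi_j(v)$, then up to a constant
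\[
\Lambda_l=\log\frac{q_{l,j}(y(v))}{p_j(v)}+\sum_{i:\,v_i>v}\log\frac{q_{l,j_i}((i+1)/n)}{q_{l,j_i}(i/n)} .
\]
By Bernstein's inequality, with the required probability every interval $I$ contains $n|I|+\tO(\sqrt{n|I|+1})$ of the $v_i$. Together with admissibility, this shows that the first term is regular.

Given such $v_i$, the summands of the second term are independent and $O(1/n)$. Their means are $\tO(n^{-3/2})$, because $p_j(v_i)=q_{l,j}(i/n)+\tO(n^{-1/2})$ and $\sum_jq_{l,j}=1$. By Hoeffding's inequality, all sums of $k$ consecutive summands are $\tO(\sqrt k/n)$ with the required probability. So the second term is regular too.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:before}}

Take $2N$ uniform points and $K=2k$. With probability at least $1-4N^2\kappa^k$ they lie in distinct cylinders of depth $k$. Given such cylinders, the $U_i$ are independent, with densities of the form $\cL^kp_w/|I_w|=1+O(\theta^k)$. So Lemma~\ref{lem:varentropy} applies for some $k=O(\log n)$, and $t_n=O(\log n)$.

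Now let $K<t_n$. By Lemma~\ref{lem:varentropy}, there is $E_0\subseteq S_{2N}$ whose probability for the pattern of $2N$ uniform points exceeds $\nu_{2N}(E_0)+1/2$. For $\sigma\in S_n$, let $F(\sigma)$ be the fraction of $2N$-subsets of positions on which $\sigma$ has a pattern in $E_0$. Put $E=\{F>\nu_{2N}(E_0)+1/4\}$.

Under $\Q$, the variable $F$ is a $U$-statistic of order $2N$ in $n$ i.i.d.\ points. The same is true under $\nu_n$, using uniform points of the unit square. Hoeffding's inequality for $U$-statistics~\cite{Hoe} bounds both $\nu_n(E)$ and $\Q(E^c)$ by $\exp(-\lfloor n/2N\rfloor/8)$. For $B\ge B_0+2$, Lemma~\ref{lem:change}(a) finishes the proof. \qed

\subsection{Proof of Proposition~\ref{prop:after}}

Let $K=t_n$, so that $D_K(N)\lesssim1$. Put
\[
M=\lceil\max(M_0,\log^{B_2}n)\rceil,\qquad t=\min\{k:\theta^k\le M^{-2}\},\qquad w_n=2t,\qquad K'=K+2t .
\]
The powers of $\log n$ hidden in $\lesssim$ will not depend on $B_2$, and we take $B_2$ much larger than all of them. Note that $M=n^{o(1)}$ and that $w_n$ has the required size.

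We divide the final deck into $M$ blocks. We show that any two blocks are exchangeable up to an error $\tO(M^{-2})$. A Poincar\'e inequality then gives mixing, at the cost of one factor of $M$.

First we record that
\begin{equation}\label{eq:small}
|I_w|\lesssim1/n\qquad(|w|=K).
\end{equation}
To see this, take $N$ uniform points, and condition on the number to the left of $I_w$ and the number $k$ inside it. The sequence is then monotone on $k$ known positions. Hence $N|I_w|-2\le\E\log k!\le D_K(N)+2\log(N+1)$.

\begin{lemma}\label{lem:zoom}
Let $J\subseteq[0,1]$ be an interval with $|J|\ge1/(2M)$, let $\|\Phi\|_\infty\lesssim n^{-1/2}$, and let $\rho$ be the density proportional to $e^\Phi1_J$. Then $D_{K+t}(\rho,N_1)\lesssim1$ for some $N_1\asymp N$.
\end{lemma}

\begin{proof}
Only $O(1)$ cylinders $I_v$ with $v\in\mathcal V_{|J|}$ meet $J$, and all have $|v|\le t$. For a small constant $c_0$, put
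\[
g_v=c_0\,p_v\cdot\rho\circ\psi_v,\qquad g_v^0=c_0\,p_v/|J|,\qquad J_v=\psi_v^{-1}(J).
\]
The function $g_v^0$ is uniformly Lipschitz, with values in $[c,1/4]$. The function $g_v$ equals $g_v^0+\tO(n^{-1/2})$ on $J_v$ and vanishes elsewhere.

Draw $k\sim\Bin(N,c_0)$ points from $\rho$. The number $k_v$ in $I_v$ has law $\Bin(N,\int g_v)$. Given these numbers, the parts of the sequence coming from different cylinders are independent. The map $T^{|v|}$ is monotone on $I_v$, and it sends the points there to a sample with density $\rho_v=g_v/\int g_v$. Therefore
\begin{equation}\label{eq:split}
\E D_{K+t}(\rho,k)\le\sum_v\E D_K(\rho_v,k_v).
\end{equation}

To bound one term, take an ordered sample $x$ of $N$ uniform points, with sequence $U$ at depth $K$. Keep each point $x_{(i)}$ independently with probability $g_v(x_{(i)})$, and let $A$ be the set of ranks kept. Then $|A|$ has the law of $k_v$, and given $|A|$ the kept points are a sample from $\rho_v$. So
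\[
\E D_K(\rho_v,k_v)\le\Ent(U\mid A)\le D_K(N)+I(x;A).
\]
Reveal which ranks lie in $J_v$, at a cost of $2\log(N+1)$. Then compare the law of $A$ with the law that keeps each such rank $i$ with probability $g_v^0(i/N)$. This gives
\[
I(x;A)\le2\log(N+1)+C\sum_{i\le N}\bigl(\E(x_{(i)}-i/N)^2+\|\Phi\|_\infty^2\bigr)\lesssim1 .
\]
Since $k\ge N_1:=\lfloor c_0N/2\rfloor$ with probability at least $1/2$, the lemma follows from~\eqref{eq:split}.
\end{proof}

\begin{lemma}\label{lem:block}
Let $\Phi=\sum_{l=1}^{K'}\phi_l\circ T^{K'-l}$, with all $\phi_l$ regular. There is a probability measure $\mu$, depending only on the $\phi_l$, with the following property. Let $J$ and $\rho$ be as in Lemma~\ref{lem:zoom}, and let $2\le k\le2n/M$. Then the sequence $U$ at depth $K'$ of $k$ points drawn from $\rho$ satisfies $\Hel(\operatorname{Law}(U),\mu^{\otimes k})\lesssim M^{-2}$.
\end{lemma}

\begin{proof}
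Write $\Phi=\Phi_1\circ T^{K+t}+\Phi_2$, where $\Phi_1=\sum_{l\le t}\phi_l\circ T^{t-l}$. Put $\alpha=\cL^t\Phi_1$, so that $|\alpha|\lesssim n^{-1/2}$. Let $\mu$ have density $1+\alpha-\int\alpha$. We check the two inputs of Lemma~\ref{lem:square}.

\emph{The entropy.} By Lemma~\ref{lem:zoom}, $D_{K'}(\rho,N_1)\lesssim1$, and hence $D_{K'}(\rho,1)\lesssim1/n$. By Pinsker's inequality, the image of one point is within $\tO(n^{-1/2})$ of uniform. So the mean of $\log(1+\alpha-\int\alpha)$ at this image is $\tO(1/n)$. Changing the reference measure to $\mu$ therefore leaves $D(N_1)\lesssim1$.

\emph{The marginals.} Put $i_*=\min(i,k+1-i)$. The density of $x_{(i)}$ is $e^\Phi g_i$. Here $g_i$ vanishes off $J$, and on $J$ it is a Beta density composed with the distribution function of $\rho$, divided by $\int_Je^\Phi$. Thus $g_i$ is unimodal, $\int g_i\le2$, and $g_i\le CMk/\sqrt{i_*}\le Cn/\sqrt{i_*}$.

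The density of $T^{K+t}x_{(i)}$ is
\[
h_i=\sum_{|w|=K+t}p_w\cdot(e^\Phi g_i)\circ\psi_w .
\]
Replace $g_i$ by its average $c_{i,w}$ on each $I_w$. The error is at most $C\max_w|I_w|$ times the total variation of $g_i$, which is $\tO(\kappa^t/\sqrt{i_*})$ by~\eqref{eq:small}. Expanding $e^\Phi$, we obtain, uniformly on $[0,1]$,
\begin{equation}\label{eq:hi}
h_i=H_i+\Phi_1H_i+R_i+\tO\bigl(M^{-2}i_*^{-1/2}+1/n\bigr),
\end{equation}
where
\[
H_i=\sum_wc_{i,w}p_w,\qquad R_i=\sum_wc_{i,w}p_w\cdot\Phi_2\circ\psi_w .
\]
Each term of $\Phi_2\circ\psi_w$ is $\phi_l\circ\psi_{w'}$ for a nonempty word $w'$. Hence $R_i$ satisfies the bounds defining a regular function, for all $u,u'\in[0,1]$.

Put $e_i=\|h_i-1\|_1+i_*^{-1/2}$, which is at least $n^{-1/2}$. By Pinsker's inequality and Lemma~\ref{lem:zoom}, $\sum_ie_i^2\lesssim1$. By~\eqref{eq:hi}, $\|H_i-1\|_1\lesssim e_i$. Lemma~\ref{lem:map}(c) now gives $\|H_i'\|_\infty+\|H_i-1\|_\infty\lesssim Me_i$.

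Apply $\cL^t$ to~\eqref{eq:hi}. By Lemma~\ref{lem:map}(b), both $\cL^tH_i$ and $\cL^tR_i$ are constant up to $\tO(e_i/M)$. Also $\cL^t(\Phi_1H_i)=\alpha+\tO(n^{-1/2}Me_i)$. So the density $\cL^th_i$ of $U_i$ equals a constant plus $\alpha+\tO(e_i/M)$. Integrating identifies the constant, and we find $W\lesssim M^{-2}$. Since $k/N_1\lesssim1/M$, Lemma~\ref{lem:square} completes the proof.
\end{proof}

Put $L=\lfloor n/M\rfloor$. A \emph{block} is a set of $L$ consecutive positions. For a set $S$ of positions, let $\Pi_S$ be the orthogonal projection in $L^2(\nu_n)$ onto the functions invariant under permuting the entries in $S$. The next proof follows Caputo's reduction to three components~\cite{Cap}.

\begin{lemma}\label{lem:poincare}
We have $\Var_{\nu_n}(g)\le CM\max_S\|g-\Pi_Sg\|^2$, where $S$ ranges over the unions of two disjoint blocks.
\end{lemma}

\begin{proof}
Consider the Markov operator that sends a $k$-subset of an $n'$-set to a uniform $k$-subset disjoint from it. Its eigenvalues are $(-1)^j\binom kj/\binom{n'-k}j$ for $0\le j\le k$, where $j=0$ corresponds to the constants~\cite{Lov}. If $n'\ge3k$, the other eigenvalues lie in $[-\frac12,\frac14]$. This operator gives the covariance of functions of two disjoint $k$-tuples of entries of a uniform permutation, once each function is averaged over the orderings of its tuple.

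Take three disjoint blocks and fix the entries outside them. Let $g_1,g_2,g_3$ be centred functions of the respective blocks. On an eigenspace with eigenvalue $\gamma$, the cross terms in $\|g_1+g_2+g_3\|^2$ are at most $\max(2\gamma,-\gamma)\le\frac12$ times the diagonal terms. So $\|g_1+g_2+g_3\|^2\le\frac32\sum\|g_i\|^2$. Equivalently, the sum of the three projections $\Pi_S$ attached to pairs of these blocks has norm at most $3/2$ on centred functions. The sum $\mathcal H_3$ of the three operators $1-\Pi_S$ therefore satisfies $\mathcal H_3^2\ge\frac32\mathcal H_3$.

Now divide the first $ML$ positions into $M$ blocks, and let $\mathcal H=\sum(1-\Pi_S)$ over all pairs of blocks. Projections attached to disjoint pairs commute, and each pair lies in $M-2$ triples. Hence
\[
\mathcal H^2\ge\sum_{\text{triples}}\mathcal H_3^2-(M-3)\mathcal H\ge\frac M2\mathcal H .
\]
Let $g$ be centred, and let $g'$ be its projection on the kernel of $\mathcal H$. Then $\|g-g'\|^2\le M\max_S\|g-\Pi_Sg\|^2$, and $g'$ depends only on the last $n-ML$ entries. In the same way we obtain $g''$, depending only on the first $n-ML$ entries. Since $n-ML\le n/3$, the first paragraph gives $\langle g',g''\rangle\le\frac12\|g'\|\|g''\|$. Thus $\|g'\|\le2\|g'-g''\|$, and the lemma follows.
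\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:after}]
Consider $K'$ admissible passes, and let $S$ be a union of two disjoint blocks. Condition on $\omega=(x_{(i)})_{i\notin S}$. Under $\Q$, the remaining points $z_1,\dots,z_{2L}$ may be taken independent and uniform. If the blocks are adjacent, all lie in one interval. Otherwise $L$ of them lie in each of two intervals. Call this product law $\Q_\omega$. The conditional law $\Pbb_\omega$ has density proportional to $e^\Lambda$ with respect to $\Q_\omega$.

Call $\omega$ \emph{good} if these intervals have length at least $1/(2M)$ and the exceptional event of Lemma~\ref{lem:change}(c), with $B_1=B_0+2$, has $\Q_\omega$-probability at most $n^{-3}$. By Chernoff's bound, Markov's inequality, and Lemma~\ref{lem:change}(a), $\omega$ is good with $\Pbb$-probability $1-O(n^{-9})$.

Fix a good $\omega$, and take expectations under $\Q_\omega$. For $z\in[0,1]$, let $\Phi^{(i)}(z)$ be the mean of $\Lambda$ when $z_i$ is replaced by $z$. By parts (b) and (c) of Lemma~\ref{lem:change}, $\Phi^{(1)}$ is a constant plus a function $\Phi$ of the form required in Lemma~\ref{lem:block}. By part (b) and symmetry, each $\Phi^{(i)}-\Phi^{(1)}$ has oscillation $\tO(1/n)$.

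Let $\Delta_i=\E[\Lambda\mid z_1,\dots,z_i]-\E[\Lambda\mid z_1,\dots,z_{i-1}]$. The variables
\[
\Delta_i'=\Delta_i-\E[\Delta_i\mid z_i]=\Delta_i-\Phi^{(i)}(z_i)+\E\Lambda
\]
are martingale differences. Given $z_i$, the variable $\Delta_i'$ is a centred function of $z_1,\dots,z_{i-1}$ with differences $\tO(1/n)$. The bounded differences inequality gives $\|\Delta_i'\|_q\lesssim\sqrt{qL}/n$ for all $q\ge2$. We now use Rio's inequality $\|\sum\Delta_i'\|_q^2\le(q-1)\sum\|\Delta_i'\|_q^2$~\cite{Rio}. It yields
\[
\Lambda=\text{constant}+\sum_i\Phi(z_i)+\Xi,\qquad \|\Xi\|_q\lesssim q/M\quad\text{uniformly in }q\ge2 .
\]
Expanding the exponential gives $\|e^{\Xi/2}-1\|_4\lesssim1/M$.

Let $\widetilde\Q_\omega$ be the product law whose density is proportional to $\prod_ie^{\Phi(z_i)}$. This density has second moment at most $(1+\tO(1/n))^{2L}\le2$. By Cauchy--Schwarz, $(e^{\Xi/2}-1)^2$ has mean $\tO(M^{-2})$ under $\widetilde\Q_\omega$. Hence $\Hel(\Pbb_\omega,\widetilde\Q_\omega)\lesssim M^{-2}$. Apply Lemma~\ref{lem:block} to each interval; the measure $\mu$ is the same for both. We conclude that, under $\Pbb_\omega$,
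\[
\Hel\bigl(\operatorname{Law}((U_i)_{i\in S}),\mu^{\otimes2L}\bigr)\lesssim M^{-2}.
\]

Let $f$ be the density of the shuffled deck with respect to $\nu_n$. Average over $\omega$ and pass to patterns. This gives a density $f'$, invariant under permuting the entries in $S$, with $\|\sqrt f-\sqrt{f'}\|^2\lesssim M^{-2}$. So $\|\sqrt f-\Pi_S\sqrt f\|^2\lesssim M^{-2}$ for every $S$. By Lemma~\ref{lem:poincare}, the squared total variation distance is at most $2\Var_{\nu_n}(\sqrt f)\lesssim1/M$. This tends to zero by the choice of $B_2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

The obstruction is a version of Lalley's cold spots~\cite{L00}. We detect it through the discontinuities of a density, which cannot be cancelled by the smooth effects of the drift.

Let $K=t_n$. Take $r=3$, or $r=2$ if all signs are equal. For $N$ uniform points, let $h_i$ be the density of $(U_{i+1},\dots,U_{i+r})$. By Pinsker's inequality, $\sum_i\|h_i-1\|_1^2\le2rD_K(N)\lesssim1$. Explicitly,
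\[
h_i(u)=\sum_{w^1,\dots,w^r}G_i(\psi_{w^1}u_1,\psi_{w^r}u_r)\,1\{\psi_{w^1}u_1<\dots<\psi_{w^r}u_r\}\prod_{k=1}^rp_{w^k}(u_k),
\]
where the words have length $K$ and
\[
G_i(x,y)=\frac{N!}{i!\,(N-r-i)!}\,x^i(1-y)^{N-r-i}.
\]

The orderings $\pi$ of $u_1,\dots,u_r$ divide $[0,1]^r$ into simplices. On each one the indicators are constant, so $h_i$ extends to a smooth function $h_{i,\pi}$ on the closed simplex. For $x\le y$, the derivatives of $G_i$ of order $q$ are at most $N^{r+q}$. By~\eqref{eq:small} and Lemma~\ref{lem:map}(a), the derivatives of $h_{i,\pi}$ of any fixed order are therefore at most $n^4$. Approximate $h_{i,\pi}$ by Taylor polynomials on copies of the simplex scaled by $n^{-\delta}$, and use the equivalence of norms on polynomials of fixed degree. Since $\delta>0$ is arbitrary,
\begin{equation}\label{eq:sup}
\|h_{i,\pi}-1\|_\infty\le n^{o(1)}\bigl(\|h_i-1\|_1+1/n\bigr).
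\end{equation}

We now evaluate a combination of the $h_{i,\pi}$ at the centre of the cube. For $r=2$, use the coefficients $1$ and $-1$. For $r=3$, use $1$ for the two monotone orderings and $-\frac12$ for the other four. Constants cancel, and so do all terms in which the words are not all equal. The remaining terms have a common sign. With $x_w=\psi_w(\frac12)$, they sum to $\pm\chi_i$, where
\[
\chi_i=\sum_{|w|=K}p_w(\tfrac12)^rG_i(x_w,x_w)\asymp N^r\sum_{|w|=K}|I_w|^r\Pr\bigl(\Bin(N-r,x_w)=i\bigr).
\]
By~\eqref{eq:sup}, $\sum_i\chi_i^2\le n^{o(1)}$.

Let $v\in\mathcal V_{N^{-1/2}}$; by~\eqref{eq:small}, $|v|\le K$. By Chebyshev's inequality and~\eqref{eq:pressure}, the sum of $\chi_i$ over the indices within $2\sqrt N$ of $NI_v$ is at least $cN^{r/2}e^{-\tau(r)(K-|v|)}$. These index sets have size $O(\sqrt N)$ and bounded overlap. So Cauchy--Schwarz and~\eqref{eq:stopping} give
\[
\sum_i\chi_i^2\ge cN^{r-1/2}\sum_ve^{-2\tau(r)(K-|v|)}\ge c\exp\bigl(2\tau(r)(\cc_r\log N-K)\bigr).
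\]
Hence $K\ge(\cc_r-o(1))\log n$.

It remains to bound $\cc_r$. By concavity, $\tau(2r-1)\le2\tau(r)$, so $\beta_r\ge2r-1$. By Jensen's inequality, $Z_k:=\min_u\sum_{|w|=k}p_w(u)^r\ge a^{-(r-1)k}$, so $\tau(r)\le(r-1)\log a$. This gives the two stated bounds.

If the profiles are not identically $1/a$, the vector $(p_j)_j$ is nonuniform throughout some closed cylinder $I_v$. The bound on $Z_k$ is then strict for $k=|v|+1$. Since $Z_k$ is supermultiplicative, $\tau(r)<(r-1)\log a$. \qed

\subsection{Proof of Theorem~\ref{thm:location}}

Put $r=2$ in case (1) and $r=3$ in case (2), and let $K=\lceil\cc_r\log n+\sqrt{\log n}\,\rceil$. By Theorem~\ref{thm:lower} and the definition of $t_n$, it suffices to show that
\begin{equation}\label{eq:goal}
D_K(\lfloor n/2\rfloor)\le C\log n .
\end{equation}

Define the signed measures $m_u^k=\sum_{|w|=k}p_w(u)\delta_{\psi_wu}-dx$ on $[0,1]$. We rescale by $n$. For $x\in nI_w$ with $|w|=K$, put
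\[
F_u(x)=n\,m_u^K([0,x/n]),\qquad \eta(x)=n|I_w|,
\]
and let both functions vanish outside $[0,n]$. Put $A_{u,u'}(x)=\int_{(-\infty,x]}F_{u'}\,dF_u$ and $\zeta=n^{-0.499}$.

\begin{lemma}\label{lem:disc}
If $\varepsilon$ is small enough, then $\eta^{r-1}=o(\zeta)$. Moreover, the following hold uniformly in $y\le x$ and in distinct $u,u'\in(0,1)$.
\begin{enumerate}
\item If $r=2$, then $F_u=o(\zeta)$ and $|A_{u,u'}(x)-A_{u,u'}(y)|\le C\int_y^x\eta+\zeta^2$.
\item If $r=3$, then $|F_u|\le C\eta$ and $|\int_0^xF_u|+|A_{u,u'}(x)|=o(\zeta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Differentiate $\cL g$ and use $\sum_jp_j=1$. In supremum norms, with $C$ depending only on $a$,
\[
\|(\cL g)'\|\le\Bigl(a^{-2}\Bigl|\sum_js_j\Bigr|+C\varepsilon\Bigr)\|g'\|+C\|g''\|,\qquad
\|(\cL g)''\|\le C\varepsilon\|g'\|+(a^{-2}+C\varepsilon)\|g''\| .
\]
The matrix of coefficients tends to a triangular one as $\varepsilon\to0$. So there is $\lambda$, tending to $a^{1-r}$ as $\varepsilon\to0$, such that $|\int g\,dm_u^k|\le C\lambda^k\|g\|_{C^2}$.

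For $r=3$, consider also
\[
\mathcal MG(x,x')=\sum_js_jp_j(x)p_j(x')\,G(\psi_jx,\psi_jx').
\]
The corresponding matrix for the derivatives of orders $0,1,2$ tends to a triangular matrix with diagonal $(0,a^{-2},a^{-3})$. So we may also assume $\|\mathcal M^kG\|_{C^2}\le C\lambda^k\|G\|_{C^2}$.

Let $p_*=\min_{j,x}p_j(x)$, and for $|v|\le K$ put $e_v=n|I_v|\lambda^{K-|v|}$. As $\varepsilon\to0$ we have $\cc_r\log a\to\frac{2r-1}{2r-2}$. So for small $\varepsilon$,
\begin{equation}\label{eq:ev}
(n|I_v|)^{r-2}e_v\le n^{-0.4995}.
\end{equation}
For $|v|=K$ this is the bound on $\eta$. The identity $\int_{I_v}g\,dm_u^K=\int p_v\cdot g\circ\psi_v\,dm_u^{K-|v|}$ shows that the increment of $F_u$ over $nI_v$ is $O(e_v)$. Hence
\[
|F_u(x)|\le C\sum_{v:\,x\in nI_v}e_v .
\]
For $r=2$ this is $\tO(n^{-0.4995})$.

For $r=3$ we have $\lambda<p_*$, so the sum is dominated by its last term and $|F_u|\le C\eta$. In the same way $|F_u|\le Ce_v$ at the endpoints of $nI_v$. The identity above, with $g$ linear, then gives $|\int_{nI_v}F_u|\le Cn|I_v|e_v$. Any interval is a union of $O(K)$ cylinders and two parts of cylinders of depth $K$. So~\eqref{eq:ev} yields the bound on $\int_0^xF_u$.

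We use the same decomposition for $A_{u,u'}$. Its increment over $nI_v$ is
\[
O(\|F_u\|_\infty\|F_{u'}\|_\infty)+\tfrac12\Sigma_v,\qquad
\Sigma_v=\iint_{(nI_v)^2}\operatorname{sgn}(x-x')\,dF_u(x)\,dF_{u'}(x').
\]
A part of a cylinder of depth $K$ contributes $O(\|F_{u'}\|_\infty\|\eta\|_\infty)$. It remains to bound $\Sigma_v$.

For $r=2$, split the integral according to the smallest cylinder of depth at most $K$ that contains both points. Since $\lambda^2<p_*$,
\[
|\Sigma_v|\le C\sum_{I_{v'}\subseteq I_v}e_{v'}^2\le C\sum_{I_{v'}\subseteq I_v}(\lambda^2/p_*)^{K-|v'|}\int_{nI_{v'}}\eta\le C\int_{nI_v}\eta .
\]
For $r=3$, put $\mathcal A_k[G]=\iint\operatorname{sgn}(x-x')\,G\,dm_u^k\,dm_{u'}^k$. Splitting the square into the rectangles $I_j\times I_{j'}$ gives
\[
\mathcal A_k[G]=\mathcal A_{k-1}[\mathcal MG]+O(\lambda^k\|G\|_{C^2}).
\]
Thus $|\mathcal A_k[G]|\le C(k+1)\lambda^k\|G\|_{C^2}$. It follows that $|\Sigma_v|=n^2|\mathcal A_{K-|v|}[p_v\otimes p_v]|\le CKn|I_v|e_v$, and~\eqref{eq:ev} completes the proof.
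\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:location}]
\emph{An orthogonal expansion.} Run a Poisson process of rate one from $-n$. Give a point $x\in[0,n]$ the mark $T^K(x/n)$, and give every other point an independent uniform mark. Put $\ell=\lfloor n^{0.01}\rfloor$. Let $f$ be the joint density of the marks of the points numbered $\ell+1,\dots,3n$.

We will show that $\int f^2\le2$, so that these marks have relative entropy at most $1$. This implies~\eqref{eq:goal}. Indeed, conditioning on the numbers of points in $[-n,0]$ and $[0,n]$ costs $O(\log n)$ in entropy. With high probability, at least $n/2$ points lie in $[0,n]$ and all of them are among those considered.

Let $\gamma_b$ be the Gamma density with shape $b$. For a function or measure $h$, put $\Gamma_bh(x)=\int_{y>x}\gamma_b(y-x)\,h(dy)$. Then $\Gamma_b=\Gamma_1^b$, and we let $\Gamma_0$ be the identity. Write $V_uh=h\,dF_u$. Then
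\[
f(u)=\Bigl(\Gamma_\ell\prod_{i=\ell+1}^{3n}\Gamma_1(1+V_{u_i})\,1\Bigr)(-n).
\]
Expand the product according to the set $S$ of indices at which $V$ is chosen. Since $\int F_u\,du=0$, the terms are orthogonal in $L^2(du)$.

Split $S$ into \emph{groups} wherever consecutive elements differ by at least $2\ell$. Split each group into \emph{clusters} wherever they differ by at least $4$. The \emph{shape} $\mathsf g$ of a group or cluster is its list of successive differences $d_2,\dots,d_k$, and $|\mathsf g|=k$. For $2\le b\le\ell$, define
\[
\Omega_{\mathsf g,b}(x)=\sup\bigl|\Gamma_bV_{u_1}\Gamma_{d_2}V_{u_2}\cdots\Gamma_{d_k}V_{u_k}\Gamma_bh_0(x)\bigr|,
\]
where the supremum is over $|h_0|\le1$ and distinct $u_i\in(0,1)$. Put
\[
\Theta=\sup_x\sum_{\text{group shapes }\mathsf g}\ \sum_{b=0}^{3n}\bigl(\Gamma_b\Omega_{\mathsf g,\ell}(x)\bigr)^2 .
\]
Consider the terms with exactly $j$ groups as one Hilbert space valued function of the starting point. By Minkowski's inequality, placing one more group in front multiplies the supremum of its squared norm by at most $\Theta$. Hence $\int f^2\le\sum_{j\ge0}\Theta^j$, and it suffices to show $\Theta\to0$. This reduction to a uniform one-step bound is in the spirit of the exponential moment argument in~\cite{Sel}.

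\emph{One cluster.} Put $\bar\eta(x)=\int e^{-|y-x|/2}\eta(y)^{r-1}dy$, which is $o(\zeta)$. We claim that for cluster shapes $\mathsf g$,
\begin{equation}\label{eq:cluster}
\Omega_{\mathsf g,2}\le\zeta^{|\mathsf g|/4},\qquad\text{and}\qquad
\Omega_{\mathsf g,b}\le C\,\Gamma_{b-2}\bar\eta+o(\zeta)\,b^{-1/2}\quad\text{if }|\mathsf g|\le5 .
\end{equation}

Write the operator as an iterated integral over consecutive Poisson points $x_i$. The exponential weights telescope. So integrating out a point $x_i$ with $i\in S$ produces the increment of $F_u$ between $x_{i-1}$ and $x_{i+1}$. We can do this at once for any set of pairwise nonadjacent indices. Each remaining integration is dominated by a kernel $e^{-(y-x)}1_{y>x}(dy+|dF_u|(y))$. The measure $|dF_u|$ gives each $nI_w$, $|w|=K$, mass $O(n|I_w|)$. So this kernel maps $1$ to $O(1)$, and it maps both $\eta^{r-1}$ and $\bar\eta$ to $O(\bar\eta)$.

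Integrating out every second element of the cluster gives the first bound in~\eqref{eq:cluster}, since $F_u^2=o(\zeta)$. If the cluster contains two nonadjacent indices, integrating them out gives the second bound. Indeed, the two factors have product $o(\zeta^2)$ when $r=2$. When $r=3$, their product is at most $C\sum\eta(x_j)^2$, summed over the neighbouring points.

Two cases remain: a single index, and two adjacent indices. Put $h=\Gamma_bh_0$. For $q=1,2$, both $\|h^{(q)}\|_\infty$ and the total mass of the distributional derivative $\gamma_b^{(q)}$ are $O(b^{-q/2})$. For a single index, $r-1$ integrations by parts and Lemma~\ref{lem:disc} give $\Gamma_b(h\,dF_u)=o(\zeta)b^{-1/2}$.

For two adjacent indices, use the identity $\Gamma_1(h\,dF)=-hF+\Gamma_1((h-h')F)$ twice. This gives
\[
\Gamma_1V_u\Gamma_1V_{u'}h=-\Gamma_1(h\,dA_{u,u'})-F_u\,\Gamma_1\bigl((h-h')F_{u'}\bigr)+\Gamma_1\bigl((h-h')F_uF_{u'}\bigr).
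\]
After one more application of $\Gamma_1$, the last two terms are $o(\zeta^2)$ if $r=2$ and $O(\bar\eta)$ if $r=3$. For the first term, integrate by parts and use Lemma~\ref{lem:disc}. If $r=2$, we get $|\Gamma_1(h\,dA_{u,u'})|\le C\bar\eta+C\zeta^2$. If $r=3$, we get $\Gamma_b(h\,dA_{u,u'})=o(\zeta)b^{-1/2}$. This proves~\eqref{eq:cluster}.

\emph{Summation.} By~\eqref{eq:cluster}, every cluster has $\Omega_{\mathsf g,2}\le\zeta^{\max(1,|\mathsf g|/4)}$. So a group satisfies $\Omega_{\mathsf g,\ell}\le\zeta^{\max(3/2,|\mathsf g|/4)}$, unless it is a single cluster of size at most $5$. The groups obeying this bound contribute at most
\[
4n\sum_{k\ge1}(2\ell)^k\zeta^{\max(3,k/2)}=o(1)
\]
to $\Theta$. There are $O(1)$ other shapes, and $n\zeta^2/\ell\to0$. Therefore
\[
\Theta\le o(1)+C\sup_x\sum_{\ell-2\le b\le4n}\bigl(\Gamma_b\bar\eta(x)\bigr)^2 .
\]

Consider a dyadic range $R\le b<2R$. Up to an error $O(n^{-2})$, the value $\Gamma_b\bar\eta(x)$ is at most $CR^{-1/2}$ times the integral of $\eta^{r-1}$ over the points within $\sqrt R\log^2n$ of $x+b$. For $v\in\mathcal V_{\sqrt R/n}$, equation~\eqref{eq:pressure} gives $\int_{nI_v}\eta^{r-1}\asymp R^{r/2}e^{-\tau(r)(K-|v|)}$. Each $b$ involves $\tO(1)$ such cylinders, and each cylinder is involved for $\tO(\sqrt R)$ values of $b$. All the cylinders involved lie in $O(1)$ cylinders $I_{v'}$ of length $\asymp R/n$. By~\eqref{eq:stopping}, the range contributes
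\[
\lesssim R^{r-1/2+\beta_r/2}\max_{v'}e^{-2\tau(r)(K-|v'|)}=\max_{v'}\exp\bigl(2\tau(r)(\cc_r\log R+|v'|-K)\bigr).
\]
For small $\varepsilon$ we have $\cc_r\log(1/\kappa)\ge1$, so $|v'|\le\cc_r\log(n/R)+C$. The last display is therefore $\tO(e^{-2\tau(r)\sqrt{\log n}})$. There are $O(\log n)$ dyadic ranges, so $\Theta\to0$.
\end{proof}

\end{document}
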